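\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\bi}{\mathbf i}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\alt}{alt}

\begin{document}

\begin{center}
\LARGE \textbf{Traces and Hochschild homology of Yangians}\\[6mm]
\normalsize Claude. Autonomous unpublished manuscript\\[10mm]
\end{center}
\textbf{Abstract.}\\
We compute the Hochschild homology of the Yangian of any complex simple Lie algebra $\g$.
It is the tensor product of $H_*(\g)$ with a space of symmetric differential forms in the
spectral parameters. In particular the characters of the fundamental modules freely generate
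the complete algebra of traces. This determines, in all types, the invariants of the vacuum
module of the double Yangian at the critical level. We also find the higher cohomology of that
module at every level.

The proof compares the Yangian with the current algebra $\g[t]$ through alternating sums of
tensor products of fundamental modules.

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $\g$ be a complex simple Lie algebra of rank $r$, with dual Coxeter number $h^\vee$.
Drinfeld's Yangian $Y$ is a Hopf algebra that deforms the enveloping algebra of $\g[t]$.
A finite dimensional $Y$-module $V$ can be shifted by a spectral parameter $u$, and so gives a
polynomial family of traces $y \mapsto \tr_{V(u)}(y)$. These are the universal transfer matrices
of rational spin chains. Do they account for all traces on $Y$?

This question is better known in another form. The dual space of $Y$ underlies the completed
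vacuum module $\mc V_c$ of the double Yangian at level $c$. At the critical level $c=-h^\vee$
its invariant vectors are exactly the traces, see Section \ref{sec:vac}. The construction of
invariants from transfer matrices goes back to Reshetikhin and Semenov-Tian-Shansky \cite{ReSe}.
To show that there are no others, and no relations, is to prove the Yangian version of the
Feigin--Frenkel theorem \cite{FeFr}. For affine Lie algebras, Frenkel and Teleman \cite{FrTe}
also computed the higher cohomology of the vacuum module. The corresponding problem for $Y$ is to
determine its Hochschild homology.

We solve both problems. Let $X = \{1,\ldots,r\} \times \C$ be the variety that parametrizes the
fundamental $Y$-modules $V_i(a)$, and let $\Omega^*$ denote polynomial differential forms.

\begin{thm}\label{thm:A} (See Theorems \ref{thm:HH} and \ref{thm:HC}.)\\
There are isomorphisms
\[
HH_n (Y) \; \cong \; \bigoplus_{p+q=n} H_p (\g) \otimes \bigoplus_{N \geq 0} \Omega^q (X^N)^{\mf S_N} .
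\]
The Hochschild and cyclic homologies of $Y$ have filtrations whose associated graded spaces are
those of $U(\g[t])$. The unit $\C \to Y$ induces an isomorphism on periodic cyclic homology.
\end{thm}

The union of the varieties $X^N/\mf S_N$ is the space of Drinfeld polynomials, which classify the
finite dimensional irreducible $Y$-modules. Accordingly, the case $n=0$ contains Yangian analogues
of the density theorem and of the trace Paley--Wiener theorem for $p$-adic groups \cite{Kaz,BDK}.

With $\varepsilon$ the counit, define $t_{i,n} \in Y^*$ by
\[
\sum\nolimits_{n \geq 0} t_{i,n}(y) \, u^n = \tr_{V_i(u)}(y) - \dim (V_i) \, \varepsilon (y) .
\]
Let $d_1,\ldots,d_r$ be the degrees of the basic invariant polynomials on $\g$.

\begin{thm}\label{thm:B} (See Theorem \ref{thm:traces}, Proposition \ref{prop:series} and
Theorem \ref{thm:vac}.)
\begin{description}
\item[a)] The invariants of $\mc V_{-h^\vee}$, that is, the traces on $Y$, form the algebra of all
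formal series in the commuting variables $t_{i,n}$, with $1 \leq i \leq r$ and $n \geq 0$.
\item[b)] Filter $Y$ by giving degree $n+1$ to the lifts of $\g t^n$. Then the cocenter
$Y/[Y,Y]$ has Hilbert series $\prod_{i=1}^r \prod_{n \geq d_i} (1-q^n)^{-1}$, the character of
the Feigin--Frenkel center.
\item[c)] $\Ext^n_Y (\C,\mc V_{-h^\vee})$ is dual to the space in Theorem \ref{thm:A}.
At any other level, $\Ext^n_Y (\C,\mc V_c) \cong H^n (\g)$.
\end{description}
\end{thm}

Earlier work concerns degree zero, with a formal deformation parameter. There the vacuum module is
the quantum vertex algebra of Etingof and Kazhdan \cite{EtKa}. Its center at the critical level was
determined in type $A$ by Jing, Ko\v zi\'c, Molev and Yang \cite{JKMY}. Butorac, Jing and Ko\v zi\'c
\cite{BJK} determined it in type $B$ and constructed central elements in types $C$ and $D$. These
papers use explicit $R$-matrices. For quantum affine algebras, Ding and Etingof \cite{DiEt} showed
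that transfer matrices produce all singular vectors of a generic Verma module at the critical level.
To our knowledge parts a) and b) are new outside types $A$ and $B$, and $HH_n(Y)$ had not been
computed for $n>0$ in any type.

Our proof has one deep input, the computation by Fishel, Grojnowski and Teleman \cite{FGT} of the
homology of $\g[t]$ with coefficients in its symmetric algebra. Frenkel and Teleman use the same
input. We combine it with two known techniques:
\begin{itemize}
\item comparing the Hochschild complex of a filtered algebra with that of the associated graded
algebra, as in \cite{Kas} for enveloping algebras and \cite{Sol1} for graded Hecke algebras,
\item mapping Hochschild chains to differential forms by means of families of modules, as in
\cite{Sol2} for affine Hecke algebras.
\end{itemize}
The main point is that the cocycles of \cite{FGT}, after a formal change of coordinates, are given
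by traces on families of modules which lift to $Y$. We treat $\mc V_c$ only as a $Y$-module, and do
not discuss vertex operators or products on its higher cohomology.

Section 1 sets up the chain maps that we need, and Section 2 applies them to $\g[t]$. Section 3
lists standard facts about Yangians. Theorem \ref{thm:A} is proved in Section 4. In Section 5 we
classify traces, also twisted by a semisimple group element. Section 6 translates the results to
the vacuum module.

\section{Hochschild chains and differential forms}

All algebras are unital and over $\C$. For an algebra $A$ and a bimodule $M$, let
$C_n (A,M) = M \otimes A^{\otimes n}$ be the Hochschild complex, with boundary
\begin{multline*}
b (a_0 \otimes \cdots \otimes a_n) = \sum_{k=0}^{n-1} (-1)^k a_0 \otimes \cdots \otimes
a_k a_{k+1} \otimes \cdots \otimes a_n \\
+ (-1)^n a_n a_0 \otimes a_1 \otimes \cdots \otimes a_{n-1}
\end{multline*}
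and homology $H_* (A,M)$. For $M=A$ we write $C_*(A)$ and $HH_*(A)$. We put
\[
\alt (a_0 \otimes a_1 \wedge \cdots \wedge a_n) = \sum\nolimits_{w \in \mf S_n} \mathrm{sgn}(w) \,
a_0 \otimes a_{w(1)} \otimes \cdots \otimes a_{w(n)} .
\]
Our filtrations are increasing, exhaustive and zero in negative degrees. We call the filtration
degree the \emph{weight}, to distinguish it from the homological degree.

\begin{lem}\label{lem:filt}
Let $\Psi : C \to D$ be a filtered chain map, where $D$ has zero differential. Suppose that
$\gr \Psi$ is a quasi-isomorphism. Then so is $\Psi$, and $\gr H_*(C) \cong H_*(\gr C)$. Every class
in $H_*(\gr_m C)$ is the symbol of a cycle in $F_m C$.
\end{lem}
\emph{Proof.}
By induction on $m$ and the five lemma, $\Psi$ gives isomorphisms $H_*(F_m C) \to F_m D$. All three
statements follow. $\qquad \Box$
\\[2mm]

Let $V$ be a finite dimensional vector space and $\rho : A \to \End (V) \otimes \C[u_1,\ldots,u_N]$
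an algebra homomorphism. Define $\theta (\rho) : C_n (A) \to \Omega^n (\C^N)$ by
\[
\theta (\rho)(a_0 \otimes \cdots \otimes a_n) =
\frac{1}{n!} \tr \big( \rho (a_0) \, d\rho (a_1) \cdots d\rho (a_n) \big) .
\]
This is the composite of $\rho$, the generalized trace and the Hochschild--Kostant--Rosenberg map
\cite[Sections 1.2 and 1.3]{Lod}, so it vanishes on boundaries.

We need two cap products. For a derivation $D$ of $A$, the operator
\[
e_D (a_0 \otimes \cdots \otimes a_n) = (-1)^n D(a_n) a_0 \otimes a_1 \otimes \cdots \otimes a_{n-1}
\]
anticommutes with $b$. Next suppose that $A$ is a Hopf algebra. Let $\varphi : A^{\otimes p} \to \C$
be a Hochschild cocycle for the trivial bimodule, normalized to vanish when an argument is 1.
In Sweedler's notation,
\[
\tilde \varphi (a_1,\ldots,a_p) = \varphi (a_{1(1)},\ldots,a_{p(1)}) \, a_{1(2)} \cdots a_{p(2)}
\]
is a cocycle with values in $A$, because $\varphi \mapsto \tilde \varphi$ commutes with each term
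of the coboundary. We put
\[
\iota_\varphi (a_0 \otimes \cdots \otimes a_n) =
a_0 \, \tilde \varphi (a_1,\ldots,a_p) \otimes a_{p+1} \otimes \cdots \otimes a_n ,
\]
and $\iota_\varphi = 0$ for $n<p$. As for any cap product, $b \iota_\varphi = (-1)^p \iota_\varphi b$.

\begin{lem}\label{lem:cap}
\begin{description}
\item[a)] $e_D \iota_\varphi = (-1)^p \iota_\varphi e_D$.
\item[b)] Suppose that $\rho \circ D = \xi \circ \rho$ for a polynomial vector field $\xi$ on $\C^N$.
Then $\theta (\rho) (e_D z) = - i_\xi \, \theta (\rho)(z)$ for every cycle $z$, where $i_\xi$ is
contraction with $\xi$.
\end{description}
\end{lem}
\emph{Proof.}
a) is immediate from the formulas.\\
b) The homomorphism $\rho$ intertwines $e_D$ with $e_\xi$, and the generalized trace commutes with
$e_\xi$. So we may assume that $A = \C[u_1,\ldots,u_N]$ and $V = \C$. Then $HH_n(A)$ is spanned by the
cycles $\alt (p_0 \otimes p_1 \wedge \cdots \wedge p_n)$, which $\theta$ sends to
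$p_0 \, dp_1 \cdots dp_n$. The image of such a cycle under $e_\xi$ is
\[
\sum\nolimits_k (-1)^k \alt \big( \xi (p_k) p_0 \otimes p_1 \wedge \cdots \widehat{p_k} \cdots \wedge p_n \big) ,
\]
which $\theta$ sends to $-i_\xi (p_0 \, dp_1 \cdots dp_n). \qquad \Box$
\\[2mm]

Now let $A$ be a Hopf algebra with homomorphisms $\rho_i : A \to \End (V_i) \otimes \C[u]$ for
$i = 1,\ldots,r$. For a sequence $\bi = (i_1,\ldots,i_N)$ and a subset $K \subset \{1,\ldots,N\}$ let
\[
\rho_{\bi,K} : A \to \End (V_{i_1} \otimes \cdots \otimes V_{i_N}) \otimes \C[u_1,\ldots,u_N]
\]
be the following tensor product. On the $j$-th factor $A$ acts by $\rho_{i_j}$ with $u = u_j$ if
$j \in K$, and by the counit if $j \notin K$. Put
\begin{equation}\label{eq:Theta}
\Theta_\bi = \sum\nolimits_K (-1)^{N-|K|} \, \theta (\rho_{\bi,K}) .
\end{equation}
The sequences $\bi$ index the components of $X^N$, so together the $\Theta_\bi (z)$ make up a form on
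$X^N$. Let $\Theta_N (z)$ be its average over $\mf S_N$. In particular $\Theta_0$ is the counit on
$C_0 (A)$ and zero in higher degrees.

\begin{lem}\label{lem:finite}
Suppose that $A$ is generated by elements whose iterated coproducts are sums of pure tensors with at
most two entries different from 1. Then for every chain $z$ we have $\Theta_\bi (z) = 0$ whenever
$N$ is large enough.
\end{lem}
\emph{Proof.}
Let $z = a_0 \otimes \cdots \otimes a_n$, where the $a_k$ are words in the generators, of total length
$m$. Expand the $N$-fold coproducts of all letters. If $N > 2m$, each resulting term has a position $j$
where all entries are 1. The contribution of that term to $\theta (\rho_{\bi,K})(z)$ does not depend on
whether $j \in K$. Hence it cancels in \eqref{eq:Theta}. $\qquad \Box$
\\[2mm]

Under this hypothesis the $\Theta_N$ combine to a map
\[
\Theta : C_* (A) \to \mc D := \bigoplus\nolimits_{N \geq 0} \Omega^* (X^N)^{\mf S_N} ,
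\]
which vanishes on boundaries. We regard $\mc D$ as a complex with zero differential, and give
weight 1 to each $u_j$ and each $du_j$.

\section{Current algebras}

Let $G$ be the simply connected group with Lie algebra $\g$. Fix a maximal torus $T$, with Lie algebra
$\mf h$, Weyl group $W$ and fundamental weights $\omega_1,\ldots,\omega_r$. Put $L = \g[t]$ and
$U = U(L)$, where $\g t^m$ has weight $m$.

Symmetrization identifies $\Sym (L)$ with $U$, as a module for the adjoint action. By
\cite[Theorem 3.3.2]{Lod} the map
\begin{equation}\label{eq:CE}
\alt : \Sym (L) \otimes \Lambda^* L \to C_* (U)
\end{equation}
from the Chevalley--Eilenberg complex is a quasi-isomorphism. That complex is graded by weight and by
symmetric degree, and the summands of this bigrading are finite dimensional subcomplexes.

The space $\Sym (L)$ is spanned by the homogeneous terms of the series $e^\sigma$ with $\sigma \in L$.
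Thus a cochain is a formal function of $\sigma$, with values in alternating forms on $L$. Cochains are
multiplied pointwise in $\sigma$, by the wedge product. For an invariant power series
$f \in \C[[\g]]^\g$ define 0-cochains $P_{f,n}$ and 1-cochains $Q_{f,n}$, of weight $n$, by
\begin{align*}
P_f (u) = \sum\nolimits_{n \geq 0} P_{f,n} u^n & \; : \; e^\sigma \mapsto f (\sigma (u)) , \\
Q_f (u) = \sum\nolimits_{n \geq 1} Q_{f,n} u^{n-1} & \; : \;
e^\sigma \otimes \psi \mapsto df_{\sigma (u)} (\psi' (u)) .
\end{align*}
We pull back $H^* (\g)$ to $L$ along evaluation at $t=0$.

\begin{thm}\label{thm:FGT}
Let $\Phi_1,\ldots,\Phi_r$ be homogeneous free generators of $\C[\g]^\g$. The $P_{\Phi_i,n}$ and
$Q_{\Phi_i,n}$ are cocycles. The bigraded dual of $H_* (L,\Sym (L))$ is the tensor product of
$H^* (\g)$ with the free graded commutative algebra on their classes.
\end{thm}
\emph{Proof.}
For cohomology relative to $\g$, without the factor $H^*(\g)$, this is \cite[Theorem B]{FGT}. Since
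$L = \g \ltimes t\g[t]$ with $\g$ semisimple, the absolute cohomology is the product of $H^*(\g)$ and
the relative cohomology \cite{HoSe}. $\qquad \Box$
\\[2mm]

Fix cocycles $\eta_\alpha$ representing a homogeneous basis of $H^* (\g)$, and let $\{e_\alpha\}$ be
the dual basis of $H_* (\g)$.

\begin{lem}\label{lem:coord}
Suppose that $\C[[\g]]^\g = \C[[f_1,\ldots,f_r]]$ with $f_i (0) = 0$. Let $\mc M$ be the set of products
of one $\eta_\alpha$ with an ordered monomial in the $P_{f_i,n}$ and $Q_{f_i,n}$, in which no
$Q_{f_i,n}$ is repeated. Pairing with the elements of $\mc M$ is a linear bijection
\[
H_* (L,\Sym (L)) \to \bigoplus\nolimits_{\mc M} \C .
\]
In degree zero this also holds with any reductive Lie algebra in place of $\g$.
\end{lem}
\emph{Proof.}
By Theorem \ref{thm:FGT}, the full dual of the weight $m$ part of the homology is the weight $m$
part $R_m$ of
\[
R = H^* (\g) \otimes \C[[P_{\Phi_1,0},\ldots,P_{\Phi_r,0}]] \, [P_{\Phi_i,n}, Q_{\Phi_i,n} : n \geq 1] .
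\]
It is free of finite rank over the power series ring. The homology in weight $m$ is the continuous
dual of $R_m$ for the adic topology. Write $f_i = F_i (\Phi_1,\ldots,\Phi_r)$. Then
\[
P_{f_i}(u) = F_i (P_\Phi (u)) , \qquad
Q_{f_i}(u) = \sum\nolimits_j (\partial_j F_i)(P_\Phi (u)) \, Q_{\Phi_j}(u) .
\]
These formulas define a continuous, weight preserving endomorphism of the $H^*(\g)$-algebra $R$. By
the chain rule, the series inverse to $(F_1,\ldots,F_r)$ defines its inverse. So the elements of
$\mc M$ of weight $m$ are a topological basis of $R_m$, which proves the first statement.

The degree zero part of Theorem \ref{thm:FGT} is trivial for an abelian Lie algebra, and it passes to
products. Hence it holds for reductive Lie algebras, and the same argument applies. $\qquad \Box$
\\[2mm]

Let $V_1,\ldots,V_r$ be finite dimensional $G$-modules, not necessarily irreducible, such that
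\begin{equation}\label{eq:top}
\omega_i \text{ occurs once in } V_i \text{, and all other $T$-weights of } V_i \text{ are lower.}
\end{equation}

\begin{lem}\label{lem:chars}
Let $s \in T$ and let $\mf l$ be its centralizer in $\g$. The series
\[
f_i^s (x) = \tr_{V_i}(e^x s) - \tr_{V_i}(s) \qquad x \in \mf l
\]
satisfy $\C[[\mf l]]^{\mf l} = \C[[f^s_1,\ldots,f^s_r]]$.
\end{lem}
\emph{Proof.}
By \eqref{eq:top} and \cite[Chapter VI, \S 3.4]{Bou}, the characters of the $V_i$ freely generate
$\C[T]^W$. So the $f_i^s$ are coordinates in the completed local ring of $T/W$ at $s$, which is
$\C[[\mf h]]^{W_s}$. As $G$ is simply connected, the stabilizer $W_s$ is the Weyl group of $\mf l$
\cite{Ste}. Now apply Chevalley's restriction theorem to $\mf l. \qquad \Box$
\\[2mm]

Define $\rho_i^0 : U \to \End (V_i) \otimes \C[u]$ by $x t^m \mapsto u^m x$, and let $\Theta^0$ be the
resulting map $C_*(U) \to \mc D$. Suppose that $\varphi^0_\alpha$ are normalized Hochschild cocycles on
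$U(\g)$, with values in $\C$, whose antisymmetrizations are the $\eta_\alpha$. We pull them back to $U$.

\begin{prop}\label{prop:current}
The map
\[
\Psi^0 : C_* (U) \to H_* (\g) \otimes \mc D , \qquad
\Psi^0 (z) = \sum\nolimits_\alpha e_\alpha \otimes \Theta^0 (\iota_{\varphi^0_\alpha} z)
\]
is a weight preserving quasi-isomorphism.
\end{prop}
\emph{Proof.}
It is clear that $\Psi^0$ preserves weights. We evaluate it on
$z = \alt (e^\sigma \otimes \psi_1 \wedge \cdots \wedge \psi_n)$. Write $\rho = \rho^0_{\bi,K}$, and let a
superscript $(j)$ indicate the action on the $j$-th tensor factor. Then
\[
\rho (e^\sigma) = \prod\nolimits_{j \in K} \big( e^{\sigma (u_j)} \big)^{(j)} , \qquad
d\rho (\psi) = \sum\nolimits_{j \in K} \psi' (u_j)^{(j)} \, du_j .
\]
Operators on different factors commute and $du_j \wedge du_j = 0$, so the $d\rho (\psi_k)$ anticommute.
Therefore
\[
\theta (\rho)(z) = \tr \big( \rho (e^\sigma) \, d\rho (\psi_1) \cdots d\rho (\psi_n) \big) .
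\]
This is a sum over the ways to place the $\psi_k$ in distinct positions $j \in K$, and in each term the
trace factors over the positions. Put $f_i = f_i^1$, so that $(df_i)_x (y) = \tr_{V_i}(e^x y)$.
A position $j$ occupied by $\psi_k$ contributes $Q_{f_{i_j}}(u_j)$, evaluated on $\psi_k$. An unoccupied
position contributes $\tr_{V_{i_j}} (e^{\sigma (u_j)})$ if $j \in K$, and $\dim V_{i_j}$ otherwise.
The alternating sum over $K$ replaces these two by their difference $P_{f_{i_j}}(u_j)$. We find
\begin{equation}\label{eq:product}
\Theta^0_\bi \circ \alt = \sum_{E \subset \{1,\ldots,N\}} \Big( \prod_{j \notin E} P_{f_{i_j}}(u_j)
\bigwedge_{j \in E} Q_{f_{i_j}}(u_j) \Big) \bigwedge_{j \in E} du_j ,
\end{equation}
with both wedge products in increasing order of $j$. This collection of forms is already
$\mf S_N$-invariant, so averaging does not change it.

The $\psi_k$ are primitive and $\varphi^0_\alpha$ is normalized, so
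$\tilde \varphi^0_\alpha (\psi_1,\ldots,\psi_p) = \varphi^0_\alpha (\psi_1,\ldots,\psi_p) \cdot 1$.
Hence $\Theta^0_\bi \circ \iota_{\varphi^0_\alpha} \circ \alt$ is the wedge product of $\eta_\alpha$
with \eqref{eq:product}.

An invariant form on $X^N$ is specified by one free coefficient for every unordered $N$-tuple of symbols
$(i,u^n)$ and $(i,u^{n-1}du)$, with no symbol of the second kind repeated. Almost all these coefficients
must vanish. By \eqref{eq:product} the corresponding coefficients of $\Psi^0 \circ \alt$ are, up to sign,
precisely the elements of $\mc M$. The proposition now follows from \eqref{eq:CE} and Lemmas
\ref{lem:coord} and \ref{lem:chars}. $\qquad \Box$

\section{Yangians}\label{sec:Y}

The facts in this section are due to Drinfeld \cite{Dri1,Dri2} unless stated otherwise. See also
\cite[Chapter 12]{ChPr}.

Normalize the invariant form on $\g$ so that long roots have square length 2, and let
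$\mathsf C \in \g \otimes \g$ be the Casimir tensor. The Yangian $Y$ is a Hopf algebra containing $U(\g)$.
It is generated by $\g$ and by elements $J(x)$, linear in $x \in \g$, with $[x,J(y)] = J([x,y])$.
We will not need the remaining relations. The coproduct, counit and antipode satisfy
\begin{align*}
& \Delta (J(x)) = J(x) \otimes 1 + 1 \otimes J(x) + \tfrac12 [x \otimes 1, \mathsf C] , \\
& \varepsilon (J(x)) = 0 , \qquad S(J(x)) = -J(x) + \tfrac12 h^\vee x .
\end{align*}
In particular Lemma \ref{lem:finite} applies to $Y$. For $c \in \C$ there is a Hopf algebra automorphism
$\tau_c$ of $Y$, with $\tau_c (x) = x$ and $\tau_c (J(x)) = J(x) + cx$. On the generators one checks that
\begin{equation}\label{eq:S2}
S^2 = \tau_{-h^\vee} .
\end{equation}

We filter $Y$ by giving weight 0 to $\g$ and weight 1 to $J(\g)$. The PBW theorem says that
\begin{equation}\label{eq:PBW}
\gr Y \cong U
\end{equation}
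as graded Hopf algebras, where $J(x)$ has symbol $xt$. See \cite{GRW} for a proof. Thus $F_0 Y = U(\g)$.

A second filtration will occur only in Proposition \ref{prop:series}. For $x$ in a suitable basis of $\g$
there are elements $x_n \in F_n Y$ with symbol $xt^n$ and the following property. Give $x_n$ degree
$n+1$, and let $Y_{\leq m}$ be the span of the ordered monomials of degree at most $m$. Then this is an
algebra filtration and
\begin{equation}\label{eq:second}
[Y_{\leq m}, Y_{\leq m'}] \subset Y_{\leq m+m'-1} ,
\end{equation}
see \cite{KWWY} and \cite[Appendix A]{FiTs}.

For a $Y$-module $V$, let $V(a)$ be its pullback along $\tau_a$. There are finite dimensional irreducible
$Y$-modules $V_1,\ldots,V_r$, the fundamental modules, with these properties:
\begin{itemize}
\item As $\g$-modules they satisfy \eqref{eq:top}.
\item Every finite dimensional irreducible $Y$-module occurs exactly once in some
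$V_{i_1}(a_1) \otimes \cdots \otimes V_{i_N}(a_N)$, all of whose other composition factors have a lower
highest $\g$-weight.
\item $V_i (a) \otimes V_j (a') \cong V_j (a') \otimes V_i (a)$ for all but finitely many values of $a-a'$.
The isomorphism comes from the $R$-matrix, see also \cite{GTW}.
\end{itemize}
The action on $V_i(u)$ is a homomorphism $\rho_i : Y \to \End (V_i) \otimes \C[u]$. It sends $J(x)$ to
$ux$ plus a constant, so it is filtered and $\gr \rho_i = \rho_i^0$.

\section{The homology of Yangians}

The $\rho_i$ define a map $\Theta : C_*(Y) \to \mc D$. To lift all of $\Psi^0$ to $Y$, it remains to lift
the cocycles $\varphi^0_\alpha$.

\begin{lem}\label{lem:trivial}
The restriction map $H^* (Y,\C) \to H^* (U(\g),\C) \cong H^* (\g)$ is bijective.
\end{lem}
\emph{Proof.}
Since $d_i \geq 2$, all $P_{\Phi_i,n}$ and $Q_{\Phi_i,n}$ have positive symmetric degree. So Theorem
\ref{thm:FGT} shows that $H_* (U,\C) \cong H_* (L,\C)$ is concentrated in weight 0. By \eqref{eq:PBW} the
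associated graded of the complex $C_* (Y,\C)/C_* (U(\g),\C)$ is acyclic. Hence that complex is acyclic,
and so is its dual. $\qquad \Box$
\\[2mm]

We may therefore choose normalized cocycles $\varphi_\alpha$ on $Y$ that represent a homogeneous basis of
$H^*(Y,\C)$. In Proposition \ref{prop:current} we take for $\varphi^0_\alpha$ their restrictions to $U(\g)$.

\begin{thm}\label{thm:HH}
The map $\Psi (z) = \sum_\alpha e_\alpha \otimes \Theta (\iota_{\varphi_\alpha} z)$ induces an isomorphism
\[
HH_* (Y) \to H_* (\g) \otimes \mc D .
\]
Moreover $\gr HH_* (Y) \cong HH_* (U)$, and every class of weight $m$ in $HH_* (U)$ is the symbol of a
cycle in $F_m C_* (Y)$.
\end{thm}
\emph{Proof.}
By \eqref{eq:PBW}, the tensor product filtration on $C_* (Y)$ has associated graded $C_* (U)$. The coproduct
and the $\rho_i$ are filtered, so $\rho_{\bi,K}$ is filtered with $\gr \rho_{\bi,K} = \rho^0_{\bi,K}$.
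Since $d$ preserves weights, $\Theta$ is filtered and $\gr \Theta = \Theta^0$.

The cocycle $\tilde \varphi_\alpha$ is filtered as well. In its definition, a term of the coproduct can only
contribute in top weight if all the arguments of $\varphi_\alpha$ have weight 0. Hence
$\gr \iota_{\varphi_\alpha} = \iota_{\varphi^0_\alpha}$, and $\gr \Psi = \Psi^0$. Now apply Proposition
\ref{prop:current} and Lemma \ref{lem:filt}. $\qquad \Box$
\\[2mm]

Almost all this homology disappears when we twist by a shift. Let $Y_c$ be the space $Y$ with the bimodule
structure $y \cdot a \cdot y' = \tau_c (y) \, a \, y'$.

\begin{thm}\label{thm:shift}
For $c \neq 0$ we have $H_* (Y,Y_c) \cong H_* (\g)$.
\end{thm}
\emph{Proof.}
The complex $C_* (Y,Y_c)$ is the space $C_* (Y)$ with boundary $b + \delta$, where
\[
\delta (a_0 \otimes \cdots \otimes a_n) =
(-1)^n (\tau_c (a_n) - a_n) a_0 \otimes a_1 \otimes \cdots \otimes a_{n-1} .
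\]
Let $\partial$ be the derivation $d/dt$ of $U$. If $a \in F_m Y$ has symbol $\bar a$, then
$\tau_c (a) - a$ lies in $F_{m-1} Y$ and has symbol $c \, \partial \bar a$. Indeed, this holds for the
generators and is preserved by products. So $\delta$ lowers the filtration by one, with symbol
$c \, e_\partial$.

The spectral sequence of this filtered complex converges, and $E^1 = HH_* (U)$. By Theorem \ref{thm:HH}
every homogeneous class in $E^1$ has a representative $z$ with $bz = 0$. Hence $d^1 = c \, e_\partial$.

Put $\xi = \sum_j \partial / \partial u_j$, an invariant vector field on $X^N$. Then
$\rho^0_{\bi,K} \circ \partial = \xi \circ \rho^0_{\bi,K}$. By Lemma \ref{lem:cap}, $\Psi^0$ transforms
$e_\partial$ into $(-1)^{p+1} \otimes i_\xi$ on $H_p (\g) \otimes \mc D$. For $N \geq 1$ the complex
$(\Omega^* (X^N)^{\mf S_N}, i_\xi)$ is contracted by multiplication with $N^{-1} \sum_j du_j$. Thus
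$E^2 = H_* (\g)$. This lies in weight 0, so all later differentials vanish. $\qquad \Box$
\\[2mm]

The filtration of $Y$ also induces one on the cyclic bicomplex.

\begin{thm}\label{thm:HC}
\begin{description}
\item[a)] $\gr HC_n (Y) \cong HC_n (U)$ for all $n$.
\item[b)] The unit $\C \to Y$ induces an isomorphism on $HP_*$.
\end{description}
\end{thm}
\emph{Proof.}
a) The spectral sequence of this filtration has $E^1 = HC_* (U)$. We show that all homogeneous classes lift
to cycles. In weight 0 this is clear, because $F_0 Y = U(\g)$ is a subalgebra. In positive weight Connes'
periodicity operator vanishes, by Goodwillie's theorem \cite[Section 4.1]{Lod}. So there
$HH_n (U) \to HC_n (U)$ is surjective, and Theorem \ref{thm:HH} provides the lifts.\\
b) By the proof of a), $HC_* (U(\g))$ embeds in $HC_* (Y)$, and together with the image of $HH_* (Y)$ it
spans $HC_* (Y)$. The periodicity operator kills the image of $HH_*(Y)$, so it maps $HC_{n+2}(Y)$ into
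$HC_n (U(\g))$. Therefore the two inverse systems have the same $\lim$ and $\lim^1$, and
$HP_* (U(\g)) \to HP_* (Y)$ is bijective. Finally $HP_* (\C) \to HP_* (U(\g))$ is bijective by \cite{Kas}.
$\qquad \Box$

\section{Traces and finite dimensional modules}

The adjoint action of $\g$ on $Y$ is locally finite, so $G$ acts on $Y$ by filtered Hopf algebra
automorphisms. For $s \in T$ let $[Y,Y]_s$ be the span of the elements $a a' - a' s(a)$. An \emph{$s$-trace}
is a linear form on $Y$ that vanishes on $[Y,Y]_s$. An example is $y \mapsto \tr_V (y s)$, for a finite
dimensional module $V$.

The $s$-traces form an algebra under the convolution product of $Y^*$, and the product of two such
characters is the character of the tensor product. Define $s$-traces $t^s_{i,n}$ by
\[
t_i^s (u)(y) = \sum\nolimits_{n \geq 0} t^s_{i,n}(y) \, u^n =
\tr_{V_i (u)} (y s) - \tr_{V_i}(s) \, \varepsilon (y) .
\]
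They commute with each other, because $V_i (a) \otimes V_j (a') \cong V_j (a') \otimes V_i (a)$ for a Zariski
dense set of pairs $(a,a')$.

\begin{thm}\label{thm:traces}
For every $s \in T$ the map
\[
\Theta^s : Y/[Y,Y]_s \to \bigoplus\nolimits_{N \geq 0} \C[X^N]^{\mf S_N} , \qquad
y \mapsto \Big( \big( t^s_{i_1}(u_1) \cdots t^s_{i_N}(u_N) \big) (y) \Big)_\bi
\]
is bijective. Equivalently, every formal linear combination of monomials in the $t^s_{i,n}$ is a finite sum
on each $y \in Y$, and every $s$-trace is such a combination in a unique way.
\end{thm}
\emph{Proof.}
For $s=1$ this is the degree zero part of Theorem \ref{thm:HH}. In general $\Theta^s$ lands in the direct
sum by the argument of Lemma \ref{lem:finite}, since $t_i^s (u)(1) = 0$. It is filtered. Let $\mf l$ be the
centralizer of $s$ in $\g$, and consider
\begin{multline}\label{eq:three}
H_0 \big( \mf l[t], \Sym (\mf l[t]) \big) \longrightarrow U/[U,U]_s \\
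\longrightarrow \gr \big( Y/[Y,Y]_s \big) \xrightarrow{\; \gr \Theta^s \;}
\bigoplus\nolimits_N \C[X^N]^{\mf S_N} .
\end{multline}
The second map is surjective by \eqref{eq:PBW}. So is the first. Namely, for $x \in L$ and $a \in U$ we have
\[
xa - a \, s(x) = (x - s(x)) \, a + [s(x),a] .
\]
The last term has lower PBW length than the product before it, and $L = \mf l[t] \oplus (1-s)L$. By induction
on the length, $U = U(\mf l[t]) + [U,U]_s$.

The composite \eqref{eq:three} sends $e^\sigma$ to the collection of functions
$\prod_j f^s_{i_j}(\sigma (u_j))$. It is bijective by Lemmas \ref{lem:coord} and \ref{lem:chars}. Hence all
three maps are bijective, and so is $\Theta^s. \qquad \Box$
\\[2mm]

Let $R(Y)$ be the complexified Grothendieck ring of finite dimensional $Y$-modules, and $I \subset R(Y)$ the
ideal of virtual modules of dimension zero.

\begin{thm}\label{thm:PW}
\begin{description}
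\item[a)] An element of $Y$ lies in $[Y,Y]$ if and only if it has trace zero on every finite dimensional
irreducible module.
\item[b)] A linear form $\lambda$ on $R(Y)$ equals $V \mapsto \tr_V (y)$ for some $y \in Y$ if and only if
\begin{itemize}
\item $\lambda \big( V_{i_1}(a_1) \otimes \cdots \otimes V_{i_N}(a_N) \big)$ is a polynomial in
$a_1,\ldots,a_N$, for every $\bi$,
\item $\lambda$ vanishes on some power of $I$.
\end{itemize}
\end{description}
\end{thm}
\emph{Proof.}
a) If $y$ has trace zero on all irreducible modules, then on all finite dimensional modules. So
$\Theta^1 (y) = 0$, and $y \in [Y,Y]$ by Theorem \ref{thm:traces}. The converse is clear.\\
b) Put $z_i (a) = [V_i (a)] - \dim V_i$. By Section \ref{sec:Y} and induction on the highest weight, the
monomials in these elements span $R(Y)$. Those of length at least $k$ span $I^k$. The $z_i(a)$ commute, since
their characters do and since irreducible characters are linearly independent. The two conditions thus say
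exactly that the functions
\[
(a_1,\ldots,a_N) \mapsto \lambda \big( z_{i_1}(a_1) \cdots z_{i_N}(a_N) \big)
\]
make up an element of $\bigoplus_N \C[X^N]^{\mf S_N}$. For $\lambda (V) = \tr_V (y)$ this element is
$\Theta^1 (y)$. Now apply Theorem \ref{thm:traces}. $\qquad \Box$
\\[2mm]

To compare with the Feigin--Frenkel center we pass to the second filtration. Let $\bar Y_{\leq m}$ be the
image of $Y_{\leq m}$ in $Y/[Y,Y]$.

\begin{prop}\label{prop:series}
\[
\sum_{m \geq 0} \dim \big( \bar Y_{\leq m}/\bar Y_{\leq m-1} \big) \, q^m =
\prod_{i=1}^r \prod_{n \geq d_i} \frac{1}{1-q^n} .
\]
\end{prop}
\emph{Proof.}
Grade $\Sym (L)$ by giving $\g t^n$ degree $n+1$. The action of $\g t^n$ raises this degree by $n$, and
$P_{\Phi_i,n}$ has degree $d_i + n$. By Theorem \ref{thm:FGT} the right hand side is the Hilbert series of
$H_0 (L,\Sym (L)) = U/[U,U]$.

Let $U_{\leq m} \subset U$ be the symmetrization of the part of degree at most $m$. It is the span of the
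symbols of $Y_{\leq m}$, and
\[
U_{\leq m} \cap [U,U] = \sum\nolimits_n [\g t^n, U_{\leq m-n}] .
\]
Choose weight homogeneous elements of $U_{\leq m}$ that form a basis modulo this subspace, and lift them to
$y_1,\ldots,y_k \in Y_{\leq m}$. It suffices to show that these give a basis of $\bar Y_{\leq m}$.

They are linearly independent modulo $[Y,Y]$, because $\gr HH_0 (Y) = HH_0 (U)$. By \eqref{eq:second},
$[x_n, Y_{\leq m-n}] \subset Y_{\leq m}$. So we can lower the weight of any element of $Y_{\leq m}$, without
leaving $Y_{\leq m}$, by subtracting such commutators and multiples of the $y_j$. By induction on the weight
the $y_j$ span $\bar Y_{\leq m}. \qquad \Box$

\section{The vacuum module}\label{sec:vac}

For $c \in \C$ let $\mc V_c$ be the dual space $Y^*$, with the action
\[
(y \cdot f)(a) = f \big( S^{-1}(\tau_c \, y_{(2)}) \, a \, y_{(1)} \big) \qquad y,a \in Y .
\]
For $c=0$ this is the usual formula for the action of a Hopf algebra on the module over its Drinfeld double
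induced from the trivial module. The central extension of the double introduces the relative shift $\tau_c$
\cite{ReSe}. We call $\mc V_c$ the completed vacuum module at level $c$. The vacuum modules of
\cite{EtKa,JKMY,BJK} are its $\hbar$-adic forms for classical $\g$, written in terms of $R$-matrices.

\begin{thm}\label{thm:vac}
\begin{description}
\item[a)] The $Y$-invariant vectors of $\mc V_{-h^\vee}$ are the traces on $Y$. They form the algebra of all
formal series in the $t_{i,n}$.
\item[b)] For all $n \geq 0$,
\[
\Ext^n_Y (\C,\mc V_{-h^\vee}) \cong \bigoplus_{p+q=n} H^p (\g) \otimes
\prod_{N \geq 0} \big( \Omega^q (X^N)^{\mf S_N} \big)^* .
\]
\item[c)] If $c \neq -h^\vee$, then $\Ext^n_Y (\C,\mc V_c) \cong H^n (\g)$ for all $n \geq 0$. In particular the
only invariant vectors are the multiples of the counit.
\end{description}
\end{thm}
\emph{Proof.}
For a $Y$-bimodule $M$, let $M^{\mathrm{ad}}$ be the left module with action $y \cdot m = y_{(1)} \, m \, S(y_{(2)})$.
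As for any Hopf algebra with bijective antipode \cite[Section 2]{BrZh},
\[
\Ext^n_Y (\C, M^{\mathrm{ad}}) \cong H^n (Y,M) ,
\]
where the right hand side is Hochschild cohomology. For $n=0$ this is an equality of subspaces of $M$.

By \eqref{eq:S2} we have $S^{-1} \tau_c = \tau_{c+h^\vee} S$. Therefore $\mc V_c = M^{\mathrm{ad}}$, where $M$ is
the bimodule dual to $Y_{c+h^\vee}$. The Hochschild cochain complex of $M$ is dual to $C_* (Y,Y_{c+h^\vee})$, so
\[
\Ext^n_Y (\C,\mc V_c) \cong H_n (Y,Y_{c+h^\vee})^* .
\]
Part a) now follows from Theorem \ref{thm:traces}, part b) from Theorem \ref{thm:HH} and part c) from
Theorem \ref{thm:shift}. $\qquad \Box$

\end{document}
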